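\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\rvol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\epsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}

\title{Almost minimal volume entropy rigidity in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed $n$-dimensional manifold with $\sec\ls -1$ has volume entropy $h(M)\gs n-1$, with equality only if it is hyperbolic. For the opposite inequality, which holds when $Ric\gs-(n-1)$, Chen-Rong-Xu \cite{CRX} proved a stability theorem under a diameter bound. We prove stability for $\sec\ls-1$, assuming neither a lower curvature bound nor a diameter bound. If $h(M)$ is close to $n-1$, then most balls in the universal cover have almost hyperbolic volume. If in addition $n\gs4$ and the volume of $M$ is bounded, then $M$ is diffeomorphic and almost isometric to a hyperbolic manifold.
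\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed, connected, $n$-dimensional Riemannian manifold, $n\gs2$, and let $X$ be its universal cover. This paper studies the manifolds with $\sec\ls-1$ for which $X$ grows almost as slowly as possible.

Write $V_r(x)$ for the volume of the ball $B_x(r)\subset X$, and $v(r)$ for the volume of a ball of radius $r$ in the hyperbolic space $\bH^n$. The volume entropy is
\[
h(M)=\lim_{r\to\infty}\frac{\ln V_r(x)}{r}.
\]
The limit exists and does not depend on $x$, see \cite{Man}. The following result is classical.

\begin{thm}[see e.g. \cite{BW}]\label{thm:classical}
If $\sec_M\ls-1$, then $h(M)\gs n-1$. Equality holds if and only if $X$ is isometric to $\bH^n$.
\end{thm}

Hamenst\"adt \cite{Ham} proved a version for the other rank one symmetric spaces. Bourdon \cite{Bou} and Bonk-Kleiner \cite{BK} proved versions for $CAT(-1)$ spaces. Recently, Jin-Zhu \cite{JZ} and Jin-Wang-Zhu \cite{JWZ} obtained the corresponding rigidity for the bottom of the spectrum and for the Cheeger constant.

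When $Ric_M\gs-(n-1)$, we have instead $h(M)\ls n-1$, and Ledrappier-Wang \cite{LW} showed that equality again forces $X=\bH^n$. On this side, the almost equality case is also understood.

\begin{thm}[\cite{CRX}]\label{thm:CRX}
Given $n$ and $D$, there is $\eps>0$ such that a closed $n$-manifold with $Ric\gs-(n-1)$, diameter $\ls D$ and $h(M)\gs n-1-\eps$ is diffeomorphic to a hyperbolic manifold.
\end{thm}

Is Theorem \ref{thm:classical} stable as well? Some bound on the size of $M$ is necessary. For every $n\gs4$ and $\eps>0$, Gromov-Thurston \cite{GT} constructed closed manifolds with $-1-\eps\ls\sec\ls-1$ which admit no hyperbolic metric. Compactness methods are available in two situations. If the volume is bounded above and the curvature is also bounded below, Gromov \cite{Gro} bounded the diameter for $n\gs4$. If the diameter is bounded, Besson-Courtois-Gallot-Sambusetti \cite{BCGS} showed that the entropy controls the packing of balls in $X$; see also Cavallucci \cite{Cav}. These estimates depend on the lower curvature bound or on the diameter. We know of no earlier stability result without one of them. Our main theorem only needs a bound on the volume.

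\begin{thm}\label{thm:main}
Given $n\gs4$ and $V,\eta>0$, there is $\eps=\eps(n,V,\eta)>0$ with the following property. If $M$ is a closed $n$-dimensional manifold with
\[
\sec_M\ls-1,\qquad \rvol(M)\ls V,\qquad h(M)\ls n-1+\eps,
\]
then there is a $(1+\eta)$-bi-Lipschitz diffeomorphism from $M$ to a closed manifold of constant curvature $-1$.
\end{thm}

If $\sec_M\ls-1$, then $\rvol(M)\ls C(n)\|M\|$, where $\|M\|$ is the simplicial volume (see \cite{IY}). So the size can be measured topologically.

\begin{cor}
Let $M$ be a closed smooth manifold of dimension $n\gs4$ which admits no hyperbolic metric. There is $\eps>0$, depending only on $n$ and an upper bound for $\|M\|$, such that every metric on $M$ with $\sec\ls-1$ has volume entropy greater than $n-1+\eps$.
\end{cor}

\begin{remark}
The corollary applies to each Gromov-Thurston manifold and to each of the exotic smoothings of hyperbolic manifolds of Farrell-Jones \cite{FJ}. For $n=2,3$ there is no topological question, since every closed negatively curved manifold admits a hyperbolic metric, by uniformization and geometrization.
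\end{remark}

To explain the difficulty, we recall how Theorem \ref{thm:classical} is proved. Let $\Theta$ be the volume density of $X$ in polar coordinates. The volume entropy dominates the entropy of the Liouville measure, and by Pesin's formula the latter is the growth rate of the mean of $\ln\Theta$. Thus $h(M)\ls n-1+\eps$ gives a good bound for the mean of $\ln \Theta$. The volume of a ball, however, is an integral of $\Theta$ itself. Without a lower curvature bound, a very small set of directions may carry almost all of this volume. So this argument gives no precompactness and no Margulis lemma. The following general theorem supplies the missing estimate. It needs no bound on the size of $M$.

\begin{thm}\label{thm:general}
Given $n\gs2$ and $R,\eta>0$, there is $\eps=\eps(n,R,\eta)>0$ such that every closed $n$-dimensional manifold with $\sec_M\ls-1$ and $h(M)\ls n-1+\eps$ satisfies
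\[
\rvol\{x\in M:\ V_R(x)>(1+\eta)v(R)\}\ls\eta\,\rvol(M).
\]
\end{thm}

For the proof, we rescale the kernel $\cosh^{-s}|xy|$, with $s=n-1+3\eps$, so that it becomes doubly stochastic. An integral formula shows that the total defect in the Laplacian comparison, weighted by this kernel, is $O(\eps)$. A shadow estimate shows that, at most points, the kernel gives mass at least of order $\eps$ to a ball of fixed radius. Finally, excess volume along a short segment produces a defect along all of its extensions, so it is counted many times in the integral formula. Hence the excess is a small part of the volume of the ball.

Section 2 collects comparison estimates, the integral formula and some facts on discrete groups. Theorem \ref{thm:general} is proved in section 3. In section 4 we deduce that $M$ cannot collapse, and in section 5 we prove Theorem \ref{thm:main}.

\section{Preliminaries}
From now on $M=X/\Gamma$ is closed and $\sec_M\ls-1$. The distance is written $|xy|$. We identify subsets of $M$ and functions on $M$ with their $\Gamma$-invariant lifts to $X$. Denote by $m=\rvol/\rvol(M)$ the normalized volume of $M$, and by $\mathrm{d}y$ the Riemannian measure of $X$.

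\subsection{Preliminaries on manifolds with curvature $\ls -1$}
The following facts are standard, see \cite{BH,Cha}. For $x,y,p\in X$, the law of cosines gives
\begin{equation}\label{eq:cos}
\cosh|xp|\gs\cosh|xy|\cosh|yp|-\sinh|xy|\sinh|yp|\cos\angle xyp.
\end{equation}
Consequently, if we identify $T_xX$ with $T_o\bH^n$, the diffeomorphism
\[
\log_x:=\exp_o\circ\exp_x^{-1}:X\to\bH^n
\]
is $1$-Lipschitz. There is a universal constant $\delta_0$ such that any four points satisfy
\begin{equation}\label{eq:four}
|yz|+|xp|\ls\max\{|xy|+|zp|,\ |xz|+|yp|\}+\delta_0.
\end{equation}
We fix $r_0=2+\ln16+\delta_0$.

For a unit vector $u\in T_xX$, let $c_u(t)=\exp_x(tu)$, and write the volume element as $\Theta(u,t)\rd t\rd u$. The ratio
\[
\vartheta(u,t)=\Theta(u,t)/\sinh^{n-1}t
\]
is non-decreasing in $t$ and tends to $1$ as $t\to0$. Hence $V_r(x)\gs v(r)$, and both $V_r(x)/v(r)$ and $V_r(x)-v(r)$ are non-decreasing in $r$. For $x\ne y$, define the defect in the Laplacian comparison by
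\[
E(x,y)=\Delta_x|xy|-(n-1)\coth|xy|\gs0.
\]
The next lemma says that excess volume near $x$ is seen by the distance function of every point further along the geodesic.

\begin{lem}\label{lem:jacobi}
Given $R,\eta>0$, let $\kappa=e^{-4R}\min\{1,R^{-1}\ln(1+\eta)\}$. If $u\in T_xX$ is a unit vector with $\vartheta(u,R)>1+\eta$, then
\[
E(x,c_u(t))\gs\kappa\quad\text{for all }t\gs R+1.
\]
\end{lem}
\begin{proof}
Work in a parallel orthonormal frame normal to $c_u$. Write the Jacobi operator as $-I-Q(\tau)$, so $Q\gs0$. Fix $t\gs R+1$. Write the Hessian of the distance from $c_u(t)$, at the point $c_u(\tau)$, as $\coth(t-\tau)I+W(\tau)$. Then $W\gs0$ by Hessian comparison, and the Riccati equation reads
\[
W'=2\coth(t-\tau)W+W^2-Q.
\]
Let $w=\tr W$, so $w(0)=E(x,c_u(t))$. Since $\coth1<3/2$, we have
\[
w'+\tr Q\ls3w+w^2\quad\text{on }[0,R].
\]
Suppose $w(0)<\kappa$. The right hand side is at most $4w$ as long as $w\ls1$. Therefore $w(\tau)\ls w(0)e^{4\tau}<1$ on $[0,R]$, and
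\[
\int_0^R\tr Q\ls w(0)+4\int_0^Rw\ls w(0)e^{4R}.
\]
Next, write the Hessian of the distance from $x$ as $\coth\tau\, I+W_0(\tau)$. Then $W_0\gs0$, $W_0(0+)=0$ and $W_0'=Q-2\coth\tau\, W_0-W_0^2\ls Q$. Since $(\ln\vartheta)'=\tr W_0$, we obtain
\[
\ln\vartheta(u,R)\ls R\int_0^R\tr Q\ls Re^{4R}w(0)<\ln(1+\eta),
\]
a contradiction.
\end{proof}

\subsection{Invariant kernels and the integral formula}
For a function $F\gs0$ on $X\times X$ which is invariant under the diagonal action of $\Gamma$, set
\[
\langle F\rangle=\int_M\Big(\int_XF(x,y)\rd y\Big)\rd m(x).
\]
Decomposing $X$ into translates of a fundamental domain gives
\begin{equation}\label{eq:sym}
\langle F(x,y)\rangle=\langle F(y,x)\rangle.
\end{equation}
For $s>h(M)$, the kernel $k_s(x,y)=\cosh^{-s}|xy|$ is integrable in $y$, and $\ln k_s$ is $s$-Lipschitz in each variable. The following lemma is a version, above the critical exponent, of the integral formula of Ledrappier-Wang \cite{LW}.

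\begin{lem}\label{lem:formula}
Let $s>h(M)$, let $a$ be a positive continuous function on $M$, and put $Z(x)=\int_Xk_s(x,y)a(y)\rd y$. Then $Z\in C^2(M)$ and
\[
\frac1s\int_M|\nabla\ln Z|^2\rd m+\Big\langle\frac{k_s(x,y)a(y)}{Z(x)}\Big(\frac{s+1}{\cosh^2|xy|}+E(x,y)\tanh|xy|\Big)\Big\rangle=s+1-n.
\]
\end{lem}
\begin{proof}
The kernel $k_s$ is smooth. Since $M$ is compact, its curvature has some lower bound. So the gradient and Hessian of $k_s(\cdot,y)$ are bounded by a constant multiple of $k_s$, and we may differentiate twice under the integral. This constant is not used anywhere else. From
\[
\Delta_x\cosh|xy|=n\cosh|xy|+E(x,y)\sinh|xy|
\]
we get
\[
\Delta_xk_s=sk_s\Big(s+1-n-\frac{s+1}{\cosh^2|xy|}-E(x,y)\tanh|xy|\Big).
\]
Multiply by $a(y)/Z(x)$ and integrate. It remains to note that $\int_M\Delta Z/Z=\int_M|\nabla\ln Z|^2$.
\end{proof}

We choose the weight $a$ by the continuous analogue of Sinkhorn's scaling of a positive matrix \cite{Sin}.

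\begin{lem}\label{lem:scaling}
For $s>h(M)$, there is a positive function $a\in C^2(M)$ such that $\ln a$ is $s$-Lipschitz and
\[
\int_Xa(x)k_s(x,y)a(y)\rd y=1\quad\text{for all }x.
\]
\end{lem}
\begin{proof}
The $s$-Lipschitz functions on $M$ with mean zero form a compact convex subset of $C(M)$. Send such a function $f$ to $\ln\int_Xk_s(\cdot,y)e^{-f(y)}\rd y$ minus its mean. This is a continuous map of the set into itself. By Schauder's theorem it has a fixed point $f$. Thus $\int_Xk_s(x,y)e^{-f(y)}\rd y=Ce^{f(x)}$ for some $C>0$. Take $a=C^{-1/2}e^{-f}$. It is $C^2$ by Lemma \ref{lem:formula}, since $a=1/Z$.
\end{proof}

\subsection{Discrete groups}
The group $\Gamma$ is torsion free, and each $\gamma\ne1$ has a unique axis. A non-trivial virtually nilpotent subgroup of $\Gamma$ is infinite cyclic (see \cite{BH}), so its non-trivial elements share one axis. We need a theorem of Breuillard-Green-Tao.

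\begin{thm}[Corollary 11.2, \cite{BGT}]\label{thm:BGT}
For every $K\gs1$ there is an integer $K'\gs1$ with the following property. Suppose a group is generated by a finite symmetric set $S\ni1$, and contains a finite subset $A$ with $\#A^2\ls K\#A$ and $S^{K'}\subset A$. Then the group is virtually nilpotent.
\end{thm}

Let $\Gamma_\mu(y)$ be the subgroup generated by $\{\gamma\in\Gamma:|y\,\gamma y|\ls\mu\}$. The next lemma is the generalized Margulis lemma of \cite{BGT}. We repeat the argument to show that it uses only one ball.

\begin{lem}\label{lem:margulis}
If $B_y(5)$ can be covered by $K$ balls of radius $1$ and $\mu=2/K'$, then $\Gamma_\mu(y)$ is trivial or infinite cyclic.
\end{lem}
\begin{proof}
Let $A=\{\gamma\in\Gamma_\mu(y):|y\,\gamma y|\ls2\}$. Then $A^2y\subset B_y(5)$. If $\gamma,\gamma'\in A^2$ move $y$ into the same unit ball, then $\gamma'\in\gamma A$. Hence $\#A^2\ls K\#A$. Apply Theorem \ref{thm:BGT} with $S=\{\gamma:|y\,\gamma y|\ls\mu\}$.
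\end{proof}

\section{The general volume estimate}
Throughout this section, $0<\eps\ls1/3$ and $h(M)\ls n-1+\eps$. We use two exponents,
\[
\sigma=n-1+2\eps,\qquad s=n-1+3\eps,
\]
so that $h(M)<\sigma<s\ls n$. Define
\[
Z_0(x)=\int_Xk_\sigma(x,p)\rd p,\qquad G=\{x\in M:|\nabla\ln Z_0|(x)\ls\sigma/2\}.
\]
By Lemma \ref{lem:formula}, $\int_M|\nabla\ln Z_0|^2\rd m\ls2\eps\sigma$. Therefore
\begin{equation}\label{eq:G}
m(M\setminus G)\ls8\eps.
\end{equation}
At a point $y\in G$, the measure $k_\sigma(y,p)\rd p$ is not concentrated in one direction. This is enough for a form of Sullivan's shadow lemma \cite{Sul} whose constant does not depend on the diameter of $M$.

\begin{lem}\label{lem:shadow}
For $x\in X$ and an integer $j\gs0$, let $A_j(x)=\{y:j\ls|xy|<j+1\}$. Then
\[
\int_{A_j(x)\cap G}\frac{Z_0(y)}{V_{r_0}(y)}\rd y\ls7e^{\sigma(j+1)}Z_0(x).
\]
\end{lem}
\begin{proof}
For $p\in X$, let
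\[
D(p)=\{y\in A_j(x):|xy|+|yp|\ls|xp|+\ln16\}.
\]
By (\ref{eq:four}), the diameter of $D(p)$ is at most $1+\ln16+\delta_0<r_0$. So $V_{r_0}(y)\gs\rvol(D(p))$ for $y\in D(p)$, and
\begin{equation}\label{eq:D}
\int_{D(p)}\frac{\mathrm{d}y}{V_{r_0}(y)}\ls1.
\end{equation}

Fix $y\in A_j(x)\cap G$, $y\ne x$, and consider $q(p)=\tanh|yp|\cos\angle xyp$. With respect to the probability measure $Z_0(y)^{-1}k_\sigma(y,p)\rd p$, the mean of $q$ is $\sigma^{-1}$ times the derivative of $\ln Z_0$ at $y$ in the direction of $x$. So this mean is at most $1/2$. Since $q\gs-1$, the set $\{q\ls3/4\}$ has probability at least $1/7$. On this set, (\ref{eq:cos}) gives
\[
e^{|xp|}\gs\cosh|xp|\gs\frac14\cosh|xy|\cosh|yp|\gs\frac1{16}e^{|xy|+|yp|},
\]
which means that $y\in D(p)$. It follows that
\[
Z_0(y)\ls7\int_{\{p:\,y\in D(p)\}}k_\sigma(y,p)\rd p\ls7e^{\sigma(j+1)}\int_{\{p:\,y\in D(p)\}}k_\sigma(x,p)\rd p.
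\]
Divide by $V_{r_0}(y)$ and integrate in $y$. Fubini's theorem and (\ref{eq:D}) give the result.
\end{proof}

Now let $a$ be the function given by Lemma \ref{lem:scaling} for the exponent $s$, and put
\[
P(x,y)=a(x)k_s(x,y)a(y).
\]
This kernel is symmetric and has integral $1$ in each variable. In Lemma \ref{lem:formula} we now have $Z=1/a$, and every term is non-negative. Hence
\begin{equation}\label{eq:three}
\int_M|\nabla\ln a|^2\rd m\ls3n\eps,\qquad\big\langle PE\tanh|xy|\big\rangle\ls3\eps,\qquad\big\langle P\cosh^{-2}|xy|\big\rangle\ls3\eps.
\end{equation}
Since $\ln a$ is $n$-Lipschitz,
\begin{equation}\label{eq:Plower}
P(x,y)\gs e^{-2nr}a(x)^2\quad\text{whenever }|xy|\ls r.
\end{equation}
With the last inequality of (\ref{eq:three}), this gives
\begin{equation}\label{eq:upper}
\int_Ma^2V_r\rd m\ls3e^{(2n+2)r}\eps\quad\text{for every }r>0.
\end{equation}
The shadow estimate gives a lower bound of the same order at most points.

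\begin{lem}\label{lem:lower}
There is $C_1=C_1(n)$ such that, for every $\lambda>0$,
\[
m\{a^2V_{r_0}\ls\lambda\eps\}\ls16\eps+C_1\sqrt\lambda.
\]
\end{lem}
\begin{proof}
Let $S=\{x\in G:a(x)^2V_{r_0}(x)\ls\lambda\eps\}$. Let $\chi_j(x,y)$ be the characteristic function of the set of pairs with $x\in S$ and $y\in A_j(x)\cap G$. Put
\[
\omega(x,y)=\frac{Z_0(y)V_{r_0}(x)}{Z_0(x)V_{r_0}(y)},\qquad\text{so that }\ \omega(x,y)\,\omega(y,x)=1.
\]
By Lemma \ref{lem:shadow}, $\int_{A_j(x)\cap G}\omega(x,y)\rd y\ls7e^{\sigma(j+1)}V_{r_0}(x)$. We apply the Cauchy-Schwarz inequality. In the second factor we exchange the variables by (\ref{eq:sym}), and use $S\subset G$. This gives
\[
\begin{aligned}
\langle\chi_j\,a(x)a(y)\rangle&\ls\langle\chi_j\,a(x)^2\omega(x,y)\rangle^{1/2}\,\langle\chi_j\,a(y)^2\omega(y,x)\rangle^{1/2}\\
&\ls7e^{\sigma(j+1)}\Big(\int_Sa^2V_{r_0}\rd m\Big)^{1/2}\Big(\int_Ma^2V_{r_0}\rd m\Big)^{1/2}\\
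&\ls C(n)\,e^{\sigma j}\eps\sqrt\lambda,
\end{aligned}
\]
where the last step uses (\ref{eq:upper}). On the support of $\chi_j$ we have $k_s\ls2^ne^{-sj}$. Moreover $s-\sigma=\eps$ and $\sum_{j\gs0}e^{-\eps j}\ls2/\eps$. Summing over $j$, we obtain
\[
\langle\mathbf 1_S(x)\mathbf 1_G(y)P(x,y)\rangle\ls C_1\sqrt\lambda.
\]
Since $P$ has integral $1$ in each variable, the left hand side is at least $m(S)-m(M\setminus G)$. By (\ref{eq:G}), $m(S)\ls8\eps+C_1\sqrt\lambda$. The points outside $G$ add at most $8\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Since $V_R/v(R)$ is non-decreasing in $R$, we may assume $R\gs r_0$. It suffices to show that, for $0<\eta<1/2$ and $\eps$ small in terms of $n,R,\eta$,
\begin{equation}\label{eq:goal}
m\Big\{V_R>\frac{1+\eta}{1-\eta}\,v(R)\Big\}\ls4\eta.
\end{equation}
Let $U_x$ be the set of unit vectors $u\in T_xX$ with $\vartheta(u,R)>1+\eta$. Define
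\[
F(u,t)=P(x,c_u(t))\,\Theta(u,t),\qquad\beta(x)=\int_{U_x}F(u,R)\rd u.
\]
The proof has three steps.

\textit{Step 1, bound the excess volume by $\beta$.}

For $u\notin U_x$ and $t\ls R$, we have $\vartheta(u,t)\ls1+\eta$. For $u\in U_x$ and $t\ls R$, (\ref{eq:Plower}) gives $\Theta(u,t)\ls\Theta(u,R)\ls e^{2nR}a(x)^{-2}F(u,R)$. Integrating in polar coordinates,
\begin{equation}\label{eq:excess}
V_R(x)\ls(1+\eta)v(R)+Re^{2nR}\,\frac{\beta(x)}{a(x)^2}.
\end{equation}

\textit{Step 2, estimate $\beta$ by extending the geodesics.}

Let $g=|\nabla\ln a|+3\eps$. Since $\partial_t\ln\Theta\gs n-1$ and $\partial_t\ln\cosh^{-s}t\gs-s$, we have
\[
\partial_tF(u,t)\gs-g(c_u(t))F(u,t).
\]
Let $L\gs1$ and $R'=R+1+L$. For every $t\in[R+1,R']$, it follows that
\[
F(u,R)\ls F(u,t)+\int_0^{R'}g(c_u(\tau))F(u,\tau)\rd\tau.
\]
If $u\in U_x$, then $E(x,c_u(t))\tanh t\gs\kappa/2$ for these $t$, by Lemma \ref{lem:jacobi}. Average over $t\in[R+1,R']$ and integrate over $u\in U_x$. We get
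\begin{equation}\label{eq:beta}
\beta(x)\ls\frac{2}{\kappa L}\int_XP(x,y)E(x,y)\tanh|xy|\rd y+\int_{B_x(R')}P(x,y)g(y)\rd y.
\end{equation}

For $\Lambda>0$, let $\Omega=\{a^2V_{2R'}\ls\Lambda\eps\}$. By (\ref{eq:upper}),
\begin{equation}\label{eq:Omega}
m(M\setminus\Omega)\ls3e^{(4n+4)R'}\Lambda^{-1}.
\end{equation}
Suppose that $B_y(R')$ contains a point $x_0\in\Omega$. Then $B_y(R')\subset B_{x_0}(2R')$, and for $x\in B_y(R')$ we have $P(x,y)\ls a(x)a(y)\ls e^{3nR'}a(x_0)^2$. Thus, for every $y\in X$,
\[
\int_{B_y(R')\cap\Omega}P(x,y)\rd x\ls e^{3nR'}\Lambda\eps.
\]
Now integrate (\ref{eq:beta}) over $\Omega$, and exchange the variables in the last term by (\ref{eq:sym}). The first two inequalities of (\ref{eq:three}) give
\begin{equation}\label{eq:betamean}
\int_\Omega\beta\rd m\ls\eps\Big(\frac6{\kappa L}+e^{3nR'}\Lambda\big(\sqrt{3n\eps}+3\eps\big)\Big).
\end{equation}

\textit{Step 3, choose the constants.}

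First choose $\lambda$ with $C_1\sqrt\lambda=\eta$, and put $\theta=\eta\lambda R^{-1}e^{-2nR}$. Next choose $L$ so that $6/(\kappa L)\ls\eta\theta/2$. Then choose $\Lambda$ so that the right hand side of (\ref{eq:Omega}) is at most $\eta$. These constants depend only on $n,R,\eta$. Finally, let $\eps\ls\eta/16$ be so small that the right hand side of (\ref{eq:betamean}) is at most $\eta\theta\eps$. Then
\[
m\{x\in\Omega:\beta(x)>\theta\eps\}\ls\eta.
\]
Together with (\ref{eq:Omega}) and Lemma \ref{lem:lower}, this shows that outside a set of $m$-measure at most $4\eta$,
\[
\beta(x)\ls\theta\eps\qquad\text{and}\qquad a(x)^2V_R(x)\gs a(x)^2V_{r_0}(x)>\lambda\eps.
\]
At such a point, (\ref{eq:excess}) gives $V_R(x)\ls(1+\eta)v(R)+\eta V_R(x)$. This proves (\ref{eq:goal}).
\end{proof}

\section{Non-collapsing theorem with respect to volume entropy}
In this section we find a point with a definite injectivity radius around which $X$ is almost hyperbolic on a large scale.

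\begin{defn}
Let $r\gs1$. A point $x$ is $r$-good if $V_{3r+1}(x)<v(3r+1)+v(1/r)$.
\end{defn}

An $r$-good point is also $r'$-good for $1\ls r'\ls r$. It is known that balls of almost minimal volume are close to model balls, compare Nagano \cite{Nag}. The form we need has a short proof.

\begin{lem}\label{lem:GH}
If $x$ is $r$-good, then $\log_x$ changes distances between points of $B_x(r)$ by at most $2/r$.
\end{lem}
\begin{proof}
The map $\log_x$ takes $B_x(3r+1)$ onto the hyperbolic ball of the same radius, and it does not increase volume. So it decreases the volume of any Borel subset of $B_x(3r+1)$ by less than $v(1/r)$. Let $y,z\in B_x(r)$, and let $d\ls|yz|$ be the distance between their images. Suppose $|yz|>d+2/r$. Then $B_y(d+1/r)$ and $B_z(1/r)$ are disjoint subsets of $B_x(3r+1)$, with total volume at least $v(d+1/r)+v(1/r)$. Both are mapped into one ball of radius $d+1/r$, a contradiction.
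\end{proof}

\begin{lem}\label{lem:thin}
There are $r_1\gs1$ and $\delta>0$, depending only on $n$, such that the set
\[
T=\{x:\ x\text{ is }r_1\text{-good and }|x\,\gamma x|\ls\delta\text{ for some }\gamma\in\Gamma\setminus\{1\}\}
\]
satisfies $m(T)\ls1/2$.
\end{lem}
\begin{proof}
Let $K$ bound the cardinality of a $1/2$-separated subset of a ball of radius $5$ in $\bH^n$, and let $\mu$ be given by Lemma \ref{lem:margulis}. Let $J$ be an integer which bounds the cardinality of a $\mu/2$-separated subset of the same ball. Put $r_1=\max\{7,4/\mu\}$ and $\delta=\min\{\mu,1/J\}$.

Let $x\in T$, with $\gamma$ as in the definition. By Lemma \ref{lem:GH}, $B_y(5)$ is covered by $K$ unit balls whenever $|xy|\ls2$. So $\Gamma_\mu(y)$ is trivial or infinite cyclic for all such $y$. In particular, $\Gamma_\mu(x)$ is infinite cyclic, and its axis $\ell_x$ is the axis of $\gamma$. We discard the points of $T$ which lie on an axis; they form a null set. Let $\Psi(x)$ be the point obtained by moving $x$ a distance $2$ directly away from $\ell_x$.

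Put $y=\Psi(x)$. The points $\gamma^jy$, $0\ls j\ls J$, lie in $B_x(4)$. By Lemma \ref{lem:GH} and the choice of $J$, two of them are within distance $\mu$. Hence $\Gamma_\mu(y)$ contains a non-trivial power of $\gamma$, and its axis is $\ell_x$. So $y$ determines $\ell_x$, and then determines $x$. Thus $\Psi$ is injective. It is also $\Gamma$-equivariant, so it descends to an injective map from $T\subset M$ into $M$.

On the part of $T$ where $\ell_x$ is a given axis, $\Psi$ is the time $2$ map of the gradient flow of the distance $\rho$ to this axis. By Hessian comparison, $\Delta\rho\gs\tanh\rho$. So the Jacobian of $\Psi$ is at least $\cosh(\rho+2)/\cosh\rho\gs\cosh2>2$. There are only countably many axes, and we conclude that $2m(T)\ls1$.
\end{proof}

\begin{thm}\label{thm:thick}
Given $n\gs2$ and $r\gs1$, there is $\eps>0$ such that, if $h(M)\ls n-1+\eps$, then some $r$-good point $x$ satisfies $|x\,\gamma x|>\delta$ for all $\gamma\ne1$. In particular, $\rvol(M)\gs v(\delta/2)$.
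\end{thm}
\begin{proof}
We may assume $r\gs r_1$. By Theorem \ref{thm:general}, the $r$-good points have $m$-measure at least $3/4$ when $\eps$ is small. By Lemma \ref{lem:thin}, one of them lies outside $T$.
\end{proof}

\section{Rigidity theorem with respect to volume entropy}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the theorem fails for some $n\gs4$, $V$ and $\eta$. Then there are closed manifolds $M_i=X_i/\Gamma_i$ with $\sec\ls-1$, $\rvol(M_i)\ls V$ and $h(M_i)\to n-1$, none of which satisfies the conclusion. By Theorem \ref{thm:thick}, after passing to a subsequence, there are $i$-good points $x_i\in X_i$ with
\begin{equation}\label{eq:thick}
|x_i\,\gamma x_i|>\delta\quad\text{for all }\gamma\in\Gamma_i\setminus\{1\}.
\end{equation}
We use the same letters for base points and their images in quotients.

\textit{Step 1, the limit is a hyperbolic manifold.}

By Lemma \ref{lem:GH}, $(X_i,x_i)\to(\bH^n,o)$ in the pointed Gromov-Hausdorff sense. By section 3 of \cite{FY}, a subsequence of $\Gamma_i$ converges equivariantly to a closed group $\Gamma_\infty$ of isometries of $\bH^n$, and $(M_i,x_i)$ converges to $(N,o)$, where $N=\bH^n/\Gamma_\infty$.

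By (\ref{eq:thick}), an element of $\Gamma_\infty$ which moves $o$ by less than $\delta$ is trivial. So $\Gamma_\infty$ is discrete. Suppose $\gamma_i\to\gamma$ and $\gamma^k=1$ for some $k\gs1$. Then $\gamma_i^k=1$ for large $i$ by (\ref{eq:thick}), so $\gamma_i=1$ and $\gamma=1$. Thus $\Gamma_\infty$ is torsion free, and $N$ is a complete hyperbolic $n$-manifold.

For each $\rho$, the injectivity radius of $M_i$ on $B_{x_i}(\rho)$ has a positive lower bound independent of $i$. Otherwise some $\gamma_i\ne1$ would subconverge to an element of $\Gamma_\infty$ with a fixed point. This element is the identity, which contradicts (\ref{eq:thick}).

\textit{Step 2, construct almost isometric embeddings.}

We first note that angles converge. Let $y_i,p_i,q_i\in X_i$ converge to $y,p,q\in\bH^n$, with $p,q\ne y$. By (\ref{eq:cos}), $\limsup\angle p_iy_iq_i\ls\angle pyq$. Extend the geodesic $p_iy_i$ beyond $y_i$ by length $1$, to a point $p_i'$. These points converge to the corresponding point $p'$ on the extension of $py$. So we also have $\limsup\angle p_i'y_iq_i\ls\pi-\angle pyq$. The two angles at $y_i$ add up to $\pi$, hence
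\begin{equation}\label{eq:angle}
\angle p_iy_iq_i\to\angle pyq.
\end{equation}

We now use an embedding by distance functions, as in \cite{Yam}. Fix $\rho>2$. Let $\iota<1$ be a positive lower bound for the injectivity radii on the balls of radius $\rho+2$ about $x_i$ and $o$. Let $\chi$ be a smooth function which equals $1$ on $[0,\iota/4]$, has negative derivative on $(\iota/4,\iota/2)$, and vanishes on $[\iota/2,\infty)$. By compactness, there are points $p^1,\dots,p^k\in B_o(\rho+2)\subset N$ such that
\[
\Phi(y)=\big(\chi(|p^1y|),\dots,\chi(|p^ky|)\big)
\]
embeds a neighborhood of $\overline{B_o(\rho+1)}$ in $\bR^k$. Choose $p_i^j\in M_i$ converging to $p^j$, and define $\Phi_i$ on $M_i$ by the same formula. Let $\Pi$ be the nearest point projection to the embedded submanifold. For large $i$, the smooth map
\[
f_i=\Phi^{-1}\circ\Pi\circ\Phi_i:B_{x_i}(\rho)\to N
\]
is defined, and $f_i(y_i)\to y$ whenever $y_i\to y$.

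If $y_i\to y$, then (\ref{eq:angle}) shows that the Gram matrices $d\Phi_i\,d\Phi_i^*$ at $y_i$ converge to $d\Phi\,d\Phi^*$ at $y$. So, in orthonormal frames, every limit of $d\Phi_i$ is $d\Phi$ composed with an orthogonal transformation of $\bR^n$. It follows that the singular values of $df_i$ tend to $1$ uniformly.

The map $f_i$ is injective for large $i$. Otherwise, along a subsequence, $f_i(y_i)=f_i(z_i)$ with $y_i\ne z_i$, and both points converge to some $y$. Extend the short geodesic $y_iz_i$ to length $\iota/2$. We may assume that its endpoint converges to a point $q$. Let $u$ be the direction at $y$ of $yq$. By (\ref{eq:angle}), the derivative of $\Pi\circ\Phi_i$ along the segment $y_iz_i$ converges uniformly to $d\Phi(u)\ne0$. So this map takes different values at $y_i$ and $z_i$, a contradiction.

By lifting geodesics from $f_i(x_i)$, we see that the image of $f_i$ contains $B_o(\rho-1)$ for large $i$. Hence $\rvol(B_o(\rho-1))\ls V$. Since $\rho$ is arbitrary, $\rvol(N)\ls V$.

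\textit{Step 3, the limit is compact.}

As in \cite{Gro}, the reason is that for $n\gs4$ a cusp cannot be closed up by a tube around a geodesic. Suppose $N$ is not compact. It has finite volume, so it has a cusp. In the upper half space model, with height $t$, we may assume that $\Gamma_\infty$ contains a lattice $H\cong\bZ^{n-1}$ of horizontal translations. Let
\[
Y=\{1\ls t\ls2\}/H=T^{n-1}\times[1,2].
\]
Fix $\gamma\in H\setminus\{1\}$. Its displacement function $d_\gamma(y)=|y\,\gamma y|$ depends only on $t$ and is strictly decreasing in $t$. Let $b$ be its value at $t=3/2$.

Take $\rho$ large, and compose the projection $Y\to N$ with $f_i^{-1}$. Let $H_i\subset\Gamma_i$ and $\gamma_i\in H_i$ be the images of $H=\pi_1(Y)$ and of $\gamma$. The map lifts to a local diffeomorphism $\psi_i:Y\to X_i/H_i$. Since $H_i$ is abelian, the displacement function $d_{\gamma_i}$ descends to $X_i/H_i$. We claim that
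\begin{equation}\label{eq:disp}
d_{\gamma_i}\circ\psi_i\to d_\gamma\quad\text{uniformly on }Y.
\end{equation}
Indeed, at each $y\in Y$ the class $\gamma$ is represented by a horizontal loop of bounded length. The two sides of (\ref{eq:disp}) are the lengths of the shortest loops homotopic, with fixed base point, to its images in $M_i$ and in $N$. Balls in the universal covers are convex, so both homotopies can be taken within a bounded distance of the base point. If $\rho$ was chosen large enough, they can be transferred by $f_i$ and $f_i^{-1}$. These maps change lengths by factors tending to $1$, and (\ref{eq:disp}) follows.

Fix a large $i$. By (\ref{eq:disp}), $\gamma_i\ne1$, so $H_i$ is infinite cyclic. Moreover, $d_{\gamma_i}\circ\psi_i>b$ on $\{t=1\}$ and $d_{\gamma_i}\circ\psi_i<b$ on $\{t=2\}$. The function $d_{\gamma_i}$ is smooth and convex. It attains its minimum on the axis of $\gamma_i$, and it tends to infinity along each ray normal to the axis. Since $b$ exceeds the minimum, $b$ is a regular value, and it is attained exactly once on each of these rays. Therefore the level set
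\[
\Sigma=\{d_{\gamma_i}=b\}\subset X_i/H_i
\]
is an $S^{n-2}$-bundle over a circle. As $n\gs4$, we have $\pi_1(\Sigma)=\bZ$.

The preimage $\Sigma'=\psi_i^{-1}(\Sigma)$ is a closed hypersurface in the interior of $Y$. The local diffeomorphism $\Sigma'\to\Sigma$ is a covering, so each component of $\Sigma'$ has fundamental group $\bZ$. The torus is aspherical, so the projection of such a component to $T^{n-1}$ factors through a circle up to homotopy. Thus the projection $\Sigma'\to T^{n-1}$ has degree $0$ mod $2$. On the other hand, $\Sigma'$ and $\{t=1\}$ together bound the region $\{d_{\gamma_i}\circ\psi_i\gs b\}$. So this degree is $1$ mod $2$. The contradiction shows that $N$ is compact.

Finally, take $\rho$ larger than the diameter of $N$. For large $i$, the map $f_i$ is defined on all of $M_i$. It is an injective local diffeomorphism between closed connected $n$-manifolds, hence a diffeomorphism. By Step 2, its bi-Lipschitz constant tends to $1$. This contradicts the choice of $M_i$.
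\end{proof}

\end{document}
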